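\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts}
\usepackage{amsmath,latexsym}

\newcommand{\bepr}{{\em Proof} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}}
\newcommand{\R}{{\mathbb R}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{Admissible measure data for the multi-dimensional Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine the bounded measures that are initial data of entropy solutions of the Burgers equation in dimension $n\ge2$. They are those which charge no cylinder parallel to the last axis whose base has zero capacity, for an explicit anisotropic Sobolev norm. When $n=2$, these bases are the sets of zero logarithmic capacity. If an arbitrary measure is mollified, the limit solutions retain exactly its admissible part. We also prove uniqueness among non-negative solutions that have a modulus of continuity along a hyperplane.
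\end{abstract}

\bigskip

\paragraph{Notations.} A point of $\R^n$ is written $x=(y,z)$, where $y\in\R^{n-1}$ is {\em horizontal} and $z=x_n$ is {\em vertical}. We set $\partial_0=\partial_t$ and
$$f_j(s)=\frac{s^{j+1}}{j+1}\quad(0\le j\le n),\qquad f=(f_1,\ldots,f_n),\qquad D=1+\frac{n(n+1)}2\,.$$
The bounded signed measures form the space ${\cal M}(\R^n)$. Vague convergence is tested against $C_c$, and narrow convergence against $C_b$. We fix a smooth probability density $\rho$ supported in the unit ball, and $\rho_\epsilon$ is the associated mollifier. The letter $C$ stands for finite constants that may change from line to line.

\section{Introduction}

This paper is about the Cauchy problem for the multi-dimensional Burgers equation
\begin{equation}
\label{eq:B}
\partial_tu+\partial_1\frac{u^2}2+\cdots+\partial_n\frac{u^{n+1}}{n+1}=0,\qquad n\ge2,
\end{equation}
with a datum $a\in{\cal M}(\R^n)$. Serre \& Silvestre \cite{DSLS} solved it for $a\in L^1(\R^n)$, and asked whether a fundamental solution exists. Serre \cite{Ser} then took up measure data, mostly for $n=2$. He proved the compactness of approximate solutions when $a$ has some regularity in one direction, and left open whether their limit takes the datum $a$. For the Dirac mass he showed that one among existence, uniqueness and approximability must fail.

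We give a necessary and sufficient condition for existence, in every dimension and without any assumption on the sign or the regularity of $a$. Let $X$ be the space of Lipschitz functions $\psi(t,y)$ on $[0,\infty)\times\R^{n-1}$ that have compact support and vanish for $t\ge1$. We equip it with the norm
\begin{equation}
\label{eq:N}
N(\psi)=\sum_{j=0}^{n-1}\|\partial_j\psi\|_{L^{p_j}((0,1)\times\R^{n-1})},\qquad p_j=\frac{n+1}{n-j}\,.
\end{equation}
A compact set $K\subset\R^{n-1}$ is {\em polar} if
$$\inf\{N(\psi)\,:\,\psi\in X,\ \psi(0,\cdot)\ge1\hbox{ on }K\}=0.$$
A measure $a$ is {\em diffuse} if $|a|(K\times\R)=0$ for every polar $K$. By maximizing $|a|(E\times\R)$ over the countable unions $E$ of polar sets, one splits every measure in a unique way as
$$a=a_d+a_p,$$
where $a_d$ is diffuse and $a_p$ is carried by such a cylinder $E\times\R$. Our results are the following.
\begin{quote}
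\begin{itemize}
\item The Cauchy problem with datum $a$ has an entropy solution of finite mass {\em if and only if} $a$ is diffuse; see Theorems \ref{th:nec} and \ref{th:main}.
\item For every $a\in{\cal M}(\R^n)$, the solutions issued from $a*\rho_\epsilon$ form a relatively compact family, and each limit as $\epsilon\to0$ is a solution with initial datum $a_d$; see Theorem \ref{th:main}.
\item When $n=2$, the polar sets are exactly the compact sets of zero logarithmic capacity; see Theorem \ref{th:log}.
\item If $a\ge0$ has a modulus of continuity along a hyperplane, then the whole family converges. Its limit is the only non-negative solution with datum $a_d$ that has such a modulus; see Theorem \ref{th:uniq}.
\end{itemize}
\end{quote}
We do not know whether the non-negative solution is unique for an arbitrary diffuse $a\ge0$. Without the sign condition, uniqueness fails when $n$ is odd; see the Appendix.

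\paragraph{Link with source-solutions.}
Points are polar, so (\ref{eq:B}) has no fundamental solution, whatever $n\ge2$. When $n=2$, none of the scale-invariant data $\delta_{x_1=0}\otimes g$ studied in \cite{Ser} admits a solution, unless $g=0$, and the solutions issued from their mollifications tend to zero locally. In contrast, a planar measure $a$ is admissible as soon as the projection of $|a|$ on the $x_1$-axis has finite logarithmic energy. This allows for supports of arbitrarily small dimension, with no regularity in any direction.

\paragraph{Earlier results.}
In one space dimension, the theory is due to Liu \& Pierre \cite{LP}, with later developments in \cite{Cha,BSTT}. For $n\ge2$, the closest work that we know of is \cite{Ser}. The compactness part of our statement is a direct consequence of \cite{DSLS} and of the theorem of Lions, Perthame \& Tadmor \cite{LPT}; what is new is the identification of the initial value.

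The answer has the same form as for the heat equation with absorption. There, Brezis \& Friedman \cite{BF} discovered that a Dirac mass may be lost in the limit, and Baras \& Pierre \cite{BP} described the admissible measures by a capacity. Our $a_d$ plays the role of the reduced measure of Brezis, Marcus \& Ponce \cite{BMP}, and our proof of necessity follows the usual pattern of that theory. Since (\ref{eq:B}) has no linear part to which potential theory could be applied, sufficiency needs another argument. We build a hypersurface, backward in time, which the mass crosses only downward, and we bound its Sobolev energy by the mass that crosses it. It serves as a substitute for the backward characteristics of Dafermos \cite{Daf}.

\paragraph{Plan of the article.}
Section \ref{s:sol} collects the known facts that we use. In Section \ref{s:flux} we show that the flux is locally integrable up to $t=0$, and Section \ref{s:obs} draws the negative consequences. The existence theorem is proved in Section \ref{s:ex}, from a barrier estimate established in Section \ref{s:bar}. Polar sets are described in Section \ref{s:size}, and uniqueness is the subject of Section \ref{s:uniq}. The Appendix contains two complements.

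\section{Solutions of finite mass}\label{s:sol}

\paragraph{The semigroup.}
Let $S_t$ be Kru\v{z}kov's semigroup \cite{Kru} for (\ref{eq:B}). It preserves order and mass and contracts the $L^1$-distance, and thus extends to $L^1(\R^n)$. Two bounded entropy solutions satisfy
\begin{equation}
\label{eq:K}
\partial_t(u-v)_++{\rm div}\left({\bf1}_{u>v}(f(u)-f(v))\right)\le0,
\end{equation}
which implies the finite speed of propagation. The class of entropy solutions is invariant under the scalings and the symmetry
\begin{equation}
\label{eq:sym}
u\mapsto k^{-1}u(\tau t,\tau kx_1,\ldots,\tau k^nx_n),\qquad u\mapsto-u(t,-x_1,x_2,\ldots,(-1)^nx_n),
\end{equation}
where $k,\tau>0$.

The dispersive estimate of \cite[Theorem 1.1]{DSLS} is $\|S_tb\|_\infty^D\le Ct^{-n}\|b\|_1$, with $C=C(n)$. As shown in Section 3.1 of that paper, $S_t\max(b,\ell)-\ell$ solves (\ref{eq:B}) after a linear change of variables which preserves time and volume. By comparison, we therefore have
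\begin{equation}
\label{eq:disp}
\|(S_tb-\ell)_+\|_\infty^D\le Ct^{-n}\|(b-\ell)_+\|_1,\qquad\ell\ge0.
\end{equation}

By a {\em solution} we shall mean a bounded map $u:(0,\infty)\to L^1(\R^n)$ such that $u(t)=S_{t-s}u(s)$ for $0<s<t$. In other words, $u$ is bounded in $L^1$ and is a Kru\v{z}kov solution for $t\ge s$, for every $s>0$. It has {\em initial datum} $a$ if $u(t)\to a$ narrowly as $t\to0$.

\paragraph{Compactness.}
We use the following theorem from \cite{LPT}. Suppose that the set $\{s:\tau+\xi\cdot f'(s)=0\}$ is negligible for every $(\tau,\xi)\ne0$. Then a sequence of entropy solutions that is bounded in $L^\infty(0,\infty;L^1\cap L^\infty)$ is relatively compact in $L^1_{\rm loc}((0,\infty)\times\R^n)$. The hypothesis holds here, because a non-zero polynomial has finitely many roots.

\begin{lemma}
\label{l:comp}
Let $b_m$ be bounded in $L^1(\R^n)$. Along a subsequence, $S_tb_m\to u(t)$ in $L^1_{\rm loc}(\R^n)$ for every $t>0$, where $u$ is a solution.
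\end{lemma}

\bepr

The dispersive estimate allows us to apply the theorem above on $t\ge\tau$, for every $\tau>0$. A diagonal subsequence satisfies $S_sb_m\to u(s)$ in $L^1_{\rm loc}$ for almost every $s$, and $\|u(s)\|_1\le\liminf\|b_m\|_1$. For such an $s$, (\ref{eq:K}) gives $S_tb_m\to S_{t-s}u(s)$ in $L^1_{\rm loc}$ for every $t>s$.
\enpr

\section{The flux through a horizontal plane}\label{s:flux}

Let $0\le b\in L^1\cap L^\infty(\R^n)$ and $u(t)=S_tb$. Testing (\ref{eq:B}) against functions of $z$ alone, we find that for almost every $z_0$,
\begin{equation}
\label{eq:plane}
\int_0^T\!\!\int_{\R^{n-1}}f_n(u(t,y,z_0))\,dy\,dt=\int_{z>z_0}(u(T)-b)\,dx.
\end{equation}
The left-hand side is non-negative, so the mass moves upward. The right-hand side is at most $\|b\|_1$. As in Kato's local smoothing \cite{Kato}, this yields a gain of integrability.

\begin{prop}
\label{p:int}
Let $u$ be a solution, of any sign, and $M=\sup_t\|u(t)\|_1$. Then
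\begin{equation}
\label{eq:int}
\int_0^\infty\!\!\int_{|z|<R}|u|^{n+1}dx\,dt\le2(n+1)RM,\qquad\forall R>0.
\end{equation}
Consequently $u(t)$ has a vague limit $a\in{\cal M}(\R^n)$ as $t\to0$, and
\begin{equation}
\label{eq:weak}
\int\phi(0,\cdot)\,da+\sum_{j=0}^n\int_0^\infty\!\!\int f_j(u)\,\partial_j\phi\,dx\,dt=0
\end{equation}
for every compactly supported Lipschitz function $\phi$ on $[0,\infty)\times\R^n$.
\end{prop}

\bepr

For $t>s>0$ we have $S_{t-s}(-u(s)_-)\le u(t)\le S_{t-s}(u(s)_+)$. Apply (\ref{eq:plane}) to the upper bound and, after the symmetry in (\ref{eq:sym}), to the lower one. Integrating in $z_0$ and letting $s\to0$ gives (\ref{eq:int}). All the fluxes are thus locally integrable up to $t=0$, and we may let $s\to0$ in the weak formulation on $t>s$.
\enpr

\bigskip

This settles the integrability question raised in Paragraph 6.1 of \cite{Ser}. It also shows that for $n=2$, a self-similar solution $u=t^{-1/2}W(y/\sqrt t,z)$ with $W\in L^1$ must vanish, because $\int_{|z|<R}|u(t)|^3dx$ is then proportional to $1/t$.

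\section{Polar sets as an obstruction}\label{s:obs}

The exponent conjugate to $p_j$ is $\frac{n+1}{j+1}$, which is precisely the integrability that (\ref{eq:int}) grants to $f_j(u)$. This is the reason for the definition (\ref{eq:N}).

Two elementary facts will be used. First, integration in time gives
\begin{equation}
\label{eq:slice}
\|\psi(t,\cdot)\|_{p_0}\le N(\psi),\qquad\psi\in X,\ t\ge0,
\end{equation}
so that polar sets are Lebesgue-negligible. Second, let $K$ be polar. Replacing $\psi$ by $\min(1,2\psi_+)$, we find $\psi_i\in X$ such that
\begin{equation}
\label{eq:cut}
0\le\psi_i\le1,\qquad\psi_i(0,\cdot)=1\hbox{ near }K,\qquad N(\psi_i)\to0.
\end{equation}
Adding such functions shows that a finite union of polar sets is polar.

\begin{thm}
\label{th:nec}
The vague limit at $t=0$ of any solution is a diffuse measure.
\end{thm}

\bepr

Let $a$ be this limit, $K$ a polar set, $\psi_i$ as in (\ref{eq:cut}) and $\phi\in C^1_c(\R^n)$. Using $\phi(x)\psi_i(t,y)$ in (\ref{eq:weak}), and then the H\"older inequality and (\ref{eq:int}), we obtain
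$$\left|\int\phi\,\psi_i(0,\cdot)\,da\right|\le C\,N(\psi_i)+\int_0^1\!\!\int\psi_i\,|f(u)\cdot\nabla\phi|\,dx\,dt.$$
By (\ref{eq:slice}), $\psi_i\to0$ locally in measure, so the right-hand side tends to zero by dominated convergence. If $\phi$ is supported in $O\times\R$, where $O$ is an open neighbourhood of $K$, it follows that
$$\left|\int_{K\times\R}\phi\,da\right|\le\|\phi\|_\infty\,|a|((O\setminus K)\times\R).$$
The restriction on the support is removed by multiplying $\phi$ by a cut-off in $y$ equal to $1$ on $K$. Letting $O$ shrink to $K$, we see that the restriction of $a$ to $K\times\R$ vanishes.
\enpr

\bigskip

The same test functions show that the part of the data which concentrates above a polar set leaves no trace at positive times.

\begin{prop}
\label{p:loss}
Let $K$ be polar. Let $b_m,b_m'\in L^1\cap L^\infty(\R^n)$ be bounded in $L^1$ and supported in a fixed slab $|z|\le R$. Assume that $\int_{y\notin O}|b_m-b_m'|\,dx\to0$ for every neighbourhood $O$ of $K$. Then $S_tb_m-S_tb_m'\to0$ in $L^1_{\rm loc}(\R^n)$ for every $t>0$.
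\end{prop}

\bepr

Write $u,u'$ for the two solutions, $w=|u-u'|$ and $q_j={\rm sgn}(u-u')(f_j(u)-f_j(u'))$, so that $q_0=w$ and $\sum_0^n\partial_jq_j\le0$.

We claim that $zq_n\ge0$ for $|z|>R$. By (\ref{eq:plane}), a non-negative datum supported in the slab yields a solution supported in $z\ge-R$. By (\ref{eq:sym}), a non-positive one yields a solution supported in $z\ge-R$ if $n$ is even, and in $z\le R$ if $n$ is odd. We now use comparison. For even $n$, the function $f_n$ is increasing, and $u=u'=0$ for $z<-R$. For odd $n$, we have $u,u'\ge0$ for $z>R$, and $u,u'\le0$ for $z<-R$. The claim follows in both cases.

Let $\theta(z)$ be a compactly supported cut-off, non-increasing in $|z|$ and equal to $1$ for $|z|\le R'$, with $R'\ge R$. Then $\theta'q_n\le0$. The test function $(1-\psi_i)\theta$ and (\ref{eq:int}) give
$$\int w(t)\,\theta\,dx\le\int w(t)\,\psi_i(t)\,\theta\,dx+\int|b_m-b_m'|\,(1-\psi_i(0))\,dx+C\,N(\psi_i).$$
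By dispersion, $\|w(t)\|_{n+1}$ is bounded independently of $m$. Thus (\ref{eq:slice}) bounds the first term on the right by $C(t)N(\psi_i)$. We let $m\to\infty$, and then $i\to\infty$.
\enpr

\section{Diffuse data}\label{s:ex}

Here is the main result.

\begin{thm}
\label{th:main}
Let $n\ge2$, $a\in{\cal M}(\R^n)$ and $u_\epsilon(t)=S_t(a*\rho_\epsilon)$. Every sequence $\epsilon\to0$ has a subsequence along which $u_\epsilon(t)$ converges in $L^1_{\rm loc}(\R^n)$ for all $t>0$. Each such limit is a solution with initial datum $a_d$.

In particular, the Cauchy problem for (\ref{eq:B}) with datum $a$ has a solution if and only if $a$ is diffuse.
\end{thm}

\paragraph{Comments.}
\begin{enumerate}
\item The datum is taken both narrowly and in the integral sense (\ref{eq:weak}). The limit satisfies $\|u(t)\|_1\le\|a_d\|_{\cal M}$, and it is non-negative when $a$ is.
\item The difficulty is that $|u_\epsilon|^{n+1}$, though locally bounded in $L^1$, might concentrate at $t=0$. Some mass would then travel a positive vertical distance in no time. We have to show that this does not happen when $a$ is diffuse.
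\end{enumerate}

\paragraph{Two tools.}
The first one controls the vertical displacement of the mass by the initial value of an element of $X$. It is proved in Section \ref{s:bar}.

\begin{prop}
\label{p:bar}
Let $0\le b\in L^1\cap L^\infty(\R^n)$, $T\in(0,1]$, $z_0\in\R$ and $\eta>0$. There exists a non-negative $\psi\in X$, vanishing for $t\ge T$, such that
\begin{equation}
\label{eq:bar}
\int_{z>z_0}S_Tb\,dx\le\int_{z>z_0-\psi(0,y)}b\,dx+\eta,\qquad\sum_{j=0}^{n-1}\iint|\partial_j\psi|^{p_j}dy\,dt\le C\|b\|_1,
\end{equation}
where $C$ depends only on $n$.
\end{prop}

The second one says that such a function is small, for small $T$, when tested against a diffuse measure.

\begin{lemma}
\label{l:dif}
Let $\mu\ge0$ be a finite measure on $\R^{n-1}$ that vanishes on polar sets, and let $L<\infty$. Denote by $\omega_L(T)$ the supremum of $\int\psi(0,\cdot)\,d\mu$ over those $\psi\in X$ that vanish for $t\ge T$ and satisfy $0\le\psi\le1$ and $N(\psi)\le L$. Then $\omega_L(T)\to0$ as $T\to0$.
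\end{lemma}

\bepr

Otherwise there are such functions $\psi_i$, with $T_i\to0$ and $\int\psi_i(0,\cdot)\,d\mu\ge c>0$. Each sequence $\partial_j\psi_i$ is bounded in the reflexive space $L^{p_j}$ and is supported in $t\le T_i$, hence tends weakly to zero. Mazur's lemma provides convex combinations $\chi_l$ of the $\psi_i$ with $N(\chi_l)\le2^{-l}$, $l\ge1$.

Let $K$ be a compact subset of the Borel set $E=\{\sum_l\chi_l(0,\cdot)=\infty\}$. For every $m$, some partial sum exceeds $m$ on $K$, while its norm is at most $1$. Thus $K$ is polar, and $\mu(E)=0$ by inner regularity. Therefore $\chi_l(0,\cdot)\to0$ $\mu$-almost everywhere. Dominated convergence contradicts $\int\chi_l(0,\cdot)\,d\mu\ge c$.
\enpr

\paragraph{Proof of Theorem \ref{th:main}.}
The subsequence is given by Lemma \ref{l:comp}; let $u$ be the limit.

Suppose first that $a$ is diffuse. We claim that for every $R$,
\begin{equation}
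\label{eq:equi}
\lim_{T\to0}\ \sup_\epsilon\int_0^T\!\!\int_{|z|<R}|u_\epsilon|^{n+1}dx\,dt=0.
\end{equation}
The function $u_\epsilon$ lies between the solutions issued from $\pm|a|*\rho_\epsilon$, and the symmetry in (\ref{eq:sym}) preserves polar sets. We may therefore assume $a\ge0$ in the proof of (\ref{eq:equi}). Let $M$ be the mass of $a$, let $\mu$ be its projection on $\R^{n-1}$, and let $b=a*\rho_\epsilon$.

Fix $d>0$. Take $\psi$ from Proposition \ref{p:bar} and set $\chi=\min(1,\psi/d)$. Then
$$\int_{z>z_0}(u_\epsilon(T)-b)\,dx\le\int_{z_0-d<z<z_0}b\,dx+\int\chi(0,y)\,b\,dx+\eta.$$
The last integral equals $\int\tilde\chi(0,\cdot)\,d\mu$, where $\tilde\chi(t,y)=\int\chi(t,y+y')\rho_\epsilon(x')\,dx'$. We have $0\le\tilde\chi\le1$ and $N(\tilde\chi)\le N(\psi)/d\le L$, where $L$ depends only on $n$, $M$ and $d$. This integral is thus at most $\omega_L(T)$, whatever $\epsilon$, $z_0$ and $\eta$. Letting $\eta\to0$, using (\ref{eq:plane}) and integrating in $z_0$, we obtain
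$$\int_0^T\!\!\int_{|z|<R}f_n(u_\epsilon)\,dx\,dt\le dM+2R\,\omega_L(T).$$
Since $d$ is arbitrary, Lemma \ref{l:dif} gives (\ref{eq:equi}).

For $\phi\in C_c^1(\R^n)$, the equation, (\ref{eq:equi}) and the H\"older inequality show that $\int(u_\epsilon(T)-a*\rho_\epsilon)\phi\,dx\to0$ as $T\to0$, uniformly in $\epsilon$. Hence $u(T)\to a$ vaguely. Because $\|u(T)\|_1\le\|a\|_{\cal M}$, the family $|u(T)|$ is tight as $T\to0$, and the convergence is narrow.

Now let $a$ be arbitrary. Up to errors that are as small as we wish in ${\cal M}$, both $a_d$ and $a_p$ are compactly supported, and $a_p$ is carried by $K\times\R$ for a single polar set $K$. Proposition \ref{p:loss} and the $L^1$-contraction imply that $u_\epsilon(t)-S_t(a_d*\rho_\epsilon)\to0$ in $L^1_{\rm loc}$. By the first case, $u$ has initial datum $a_d$. The last assertion follows from this and Theorem \ref{th:nec}.
\enpr

\section{Construction of the barrier}\label{s:bar}

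We prove here Proposition \ref{p:bar}. Throughout this section,
$$\gamma=2^{-n-6},\qquad[y]_k=\max_{1\le j\le n-1}k^{-j}|y_j|\qquad(k>0).$$

\subsection{A large value leaves a trail}

A particle of level $k$ rises at speed $k^n$. The entropy condition forces it to leave slower material below it. The following lemma quantifies this, in normalized variables. Its last step is a form of Silvestre's local $L^1$--$L^\infty$ estimate \cite{Sil}.

\begin{lemma}
\label{l:trail}
Let $B\ge1$ and $A=B^n+2$. Let $u\ge0$ be a solution, and let $P=(t_P,0)$, with $\frac12<t_P<1$, be a Lebesgue point of $u$ at which $u(P)=1$. Assume that $u\le B$ in
$$\Omega=\left\{\textstyle\frac14<t<1,\ [y]_1<A,\ |z|<1\right\}.$$
Then
$$m:=\int_{[y]_1<A,\ -5\gamma<z<-2\gamma}u(1,x)\,dx\ge c,$$
where $c>0$ depends only on $n$ and $B$.
\end{lemma}

\bepr

In this proof $C$ depends on $n$ and $B$. Set $w=(u-\frac12)_+$ and
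$$\Sigma=\{[y]_1<A-1,\ -5\gamma<z<-3\gamma\}.$$

By (\ref{eq:B}) and (\ref{eq:K}), the function $v=\min(u,\gamma)$ satisfies $\partial_tv+{\rm div}f(v)\ge0$. Moreover $0\le f_j(v)\le\gamma v$ for $1\le j\le n$. Its integral over the growing box $\Sigma+[0,\gamma(t'-t)]^n$ is therefore non-decreasing in $t'\in[t,1]$, whence $\int_\Sigma v(t)\,dx\le m$. Since $w\le Bv/\gamma$ in $\Omega$, we infer
\begin{equation}
\label{eq:slab}
\int_\Sigma w(t)\,dx\le Cm,\qquad\textstyle\frac14<t<1.
\end{equation}

Next, (\ref{eq:K}) gives $\partial_tw+{\rm div}\,q\le0$, where $2^{-n}w\le q_j\le B^nw$ in $\Omega$. Put $\sigma=\gamma B^{-n}$ and $s=t_P-\sigma$, and consider the domain
$$s-\textstyle\frac18<t<s,\qquad[y]_1<1+B^n(s-t),\qquad-5\gamma<z<2\gamma-2^{-n}(s-t).$$
It lies in $\Omega$, and its section at $t=s-\frac18$ is empty because $2^{-n}/8=8\gamma$. The flux of $(w,q)$ through its lateral and upper faces is outgoing. We integrate the inequality over this domain against the weight $\theta(z)=\min(1,\frac{z+5\gamma}{2\gamma})$, which vanishes on the lower face. The only source term is $\theta'q_n$, and it is supported in $\Sigma$. By (\ref{eq:slab}),
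$$\int_\Pi w(s)\,dx\le Cm,\qquad\Pi:=(-2\gamma,2\gamma)^n.$$

Finally, the speeds in $\Omega$ are at most $B^n$ in each direction. Thus $u(s+\tau)$ coincides with $S_\tau(u(s){\bf1}_\Pi)$ on $(-\gamma,\gamma)^n$ for $0<\tau\le\sigma$. Estimate (\ref{eq:disp}) with $\ell=\frac12$ gives $w^D\le Cm$ on $(t_P-\frac\sigma2,t_P)\times(-\gamma,\gamma)^n$. This set contains a half-ball centered at the Lebesgue point $P$, and therefore $2^{-D}\le Cm$.
\enpr

\subsection{A sequence of graphs}

By $L^1$-contraction, it suffices to prove Proposition \ref{p:bar} when $b$ has compact support. Then $u(t)=S_tb$ is bounded and compactly supported for $0\le t\le T$.

We fix constants, depending only on $n$, in the following order. Let $\lambda=2^{1/(n+2)}$ and $C_0=n\lambda/(\lambda-1)$. Choose $\Lambda>8n$ so large that
\begin{equation}
\label{eq:Lam}
2\left(\frac4{\Lambda-8n}\right)^{n+1}\le\frac{1-\lambda^{-1}}2\,,
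\end{equation}
and set
$$\Lambda_1=\Lambda+2n,\qquad B^n=\frac{2(\Lambda_1^n+3)}\gamma\,,\qquad A=B^n+2,\qquad\delta=\frac\gamma{nC_0A\Lambda_1^n}\,.$$
In particular $nC_0\delta\le\frac12$ and $A\delta\le\frac12$.

Let $t_i=2^{-i}T$ and $I_i=(t_{i+1},t_i)$. We define by induction a height $\phi_i(y)$ and a level $\kappa_i(y)$, starting from $\phi_0\equiv z_0$ and $\kappa_{-1}\equiv0$. A Lebesgue point $P=(t_P,y_P,z_P)$ of $u$ is {\em active at step $i$} if $t_P\in I_i$, if $k_P:=u(P)$ is positive, and if
\begin{equation}
\label{eq:act}
-\gamma\le\frac{\phi_i(y_P)-z_P}{t_ik_P^n}\le1.
\end{equation}
With such a point we associate the bump
$$\beta_P(y)=4k_P\left(1-\frac\delta{t_i}\,[y-y_P]_{4k_P}\right)_+.$$
We then set, the supremum of the empty family being zero,
$$\kappa_i=\max\left(\lambda\kappa_{i-1},\ \sup_{P\ {\rm active\ at\ step}\ i}\beta_P\right),\qquad\phi_{i+1}=\phi_i-t_i\kappa_i^n.$$

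The functions $\kappa_i$ are supported in a fixed compact set, and $\kappa_i\le4\lambda^i\|b\|_\infty$. Since $\lambda^{n+1}=2/\lambda$, the energies
$$E_i:=t_i\int\kappa_i^{n+1}dy$$
have a finite sum. Our goal is to bound this sum by $C\|b\|_1$.

\paragraph{Regularity.}
For $1\le j\le n-1$, the power $\kappa_i^j$ is Lipschitz in the variable $y_j$, with constant $j\delta/t_i$. Indeed each $\beta_P$ has this property, so does $\lambda\kappa_{i-1}$ by induction because $\lambda^j\le2$, and it passes to suprema.

There are two consequences. First, $\kappa_i^n$ is Lipschitz and $t_i|\partial_j\kappa_i^n|\le n\delta\kappa_i^{n-j}$. As $\kappa_l\le\lambda^{l-i}\kappa_i$ for $l\le i$, this gives
\begin{equation}
\label{eq:slope}
\sum_{l\le i}t_l|\partial_j\kappa_l^n|\le C_0\delta\,\kappa_i^{n-j},
\end{equation}
which bounds the slopes of both $\phi_i$ and $\phi_{i+1}$. Second, let us change one coordinate at a time, and use $|r-r'|^j\le|r^j-r'^j|$ for $r,r'\ge0$, together with $(2j)^{1/j}\le2$. We find that for every $k>0$,
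\begin{equation}
\label{eq:slow}
[y-y']_k\le\frac{t_i}\delta\quad\Longrightarrow\quad|\kappa_{i+1}(y)-\kappa_{i+1}(y')|\le2nk.
\end{equation}

\paragraph{The mass crosses the graphs downward.}
Define
$$V_i=\int_{z<\phi_i(y)}u(t_i)\,dx,\qquad L_i=\left\{\phi_i-\textstyle\frac12t_i\kappa_i^n<z<\phi_i\right\},\qquad m_i=\int_{L_i}u(t_i)\,dx.$$
We claim that
\begin{equation}
\label{eq:V}
V_{i+1}\le V_i-m_i.
\end{equation}
For $t\in I_i$, let $\Phi(t,y)=\phi_i-(\frac32t_i-t)\kappa_i^n$. This graph moves from $\phi_{i+1}$ at time $t_{i+1}$ to the bottom of $L_i$ at time $t_i$. The test function $\Theta_r=\min(1,(1-\frac{z-\Phi}r)_+)$ gives
$$\left[\int u\,\Theta_r\,dx\right]_{t_{i+1}}^{t_i}=\frac1r\int_{I_i}\int_{\Phi<z<\Phi+r}J\,dx\,dt,\qquad J:=u\kappa_i^n+\sum_{j=1}^{n-1}f_j(u)\partial_j\Phi-f_n(u).$$
By (\ref{eq:slope}) we have $|\partial_j\Phi|\le C_0\delta\kappa_i^{n-j}$. Where $u\le\kappa_i$, this implies
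$$J\ge u\kappa_i^n\left(1-nC_0\delta-\frac1{n+1}\right)\ge0.$$
Consider instead a Lebesgue point of the layer $\Phi<z<\Phi+r$ at which $u>\kappa_i$. It is not active, since $\kappa_i\ge4u$ at active points. It satisfies the upper inequality in (\ref{eq:act}), because $\phi_i-z<t_i\kappa_i^n$. Hence it violates the lower one, and $\gamma t_iu^n<z-\phi_i<r$. At such a point $J\ge-u^{n+1}\ge-(r/(\gamma t_i))^{1+1/n}$. As $u$ has compact support, letting $r\to0$ proves (\ref{eq:V}). In particular,
\begin{equation}
\label{eq:summ}
V_i\le V_0,\qquad\sum_im_i\le\|b\|_1.
\end{equation}

\subsection{The energy estimate}

Let $P$ be active at step $i$. We call it {\em good} if $\kappa_{i+1}(y_P)\le\Lambda k_P$, and {\em bad} otherwise. The energy of the good bumps will be bounded by $m_i$, and that of the bad ones by a small fraction of $E_{i+1}$.

\paragraph{Bad points.}
If $P$ is bad, then (\ref{eq:slow}) with $k=4k_P$ gives $\kappa_{i+1}\ge(\Lambda-8n)k_P$ on the support of $\beta_P$. Thus $\beta_P\le\frac4{\Lambda-8n}\kappa_{i+1}$ everywhere, and by (\ref{eq:Lam}),
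\begin{equation}
\label{eq:bad}
t_i\int\sup_{P\ {\rm bad}}\beta_P^{n+1}\,dy\le\frac{1-\lambda^{-1}}2\,E_{i+1}.
\end{equation}

\paragraph{Good points.}
Let $P$ be good, $k=k_P$, and $R_P=\{y:[y-y_P]_k<At_i\}$. On this box, the definition of $\beta_P$ and (\ref{eq:slow}) give the first inequalities below, and then (\ref{eq:slope}) and the choice of $\delta$ give the last one:
\begin{equation}
\label{eq:box}
2k\le\kappa_i\le\kappa_{i+1}\le\Lambda_1k,\qquad|\phi_i-\phi_i(y_P)|\le nC_0\delta A\Lambda_1^n\,t_ik^n=\gamma t_ik^n.
\end{equation}

We claim that $u\le Bk$ almost everywhere in the set
$$t_i/4<t<t_i,\qquad y\in R_P,\qquad|z-z_P|<t_ik^n.$$
Let $Q=(t,y,z)$ be a Lebesgue point of this set with $t\in I_l$, where $l=i$ or $i+1$. By (\ref{eq:act}) and (\ref{eq:box}),
$$|\phi_l(y)-z|\le(\Lambda_1^n+3)\,t_ik^n\le\gamma t_l(Bk)^n.$$
If $u(Q)>Bk$, then $Q$ is active at step $l$, whence $4u(Q)\le\kappa_l(y)\le\Lambda_1k$. This is impossible because $B\ge\Lambda_1$, and the claim is proved.

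After a translation in space and the scaling (\ref{eq:sym}) with $\tau=t_i$, Lemma \ref{l:trail} applies. It tells us that $u(t_i)$ has mass at least $ck^Dt_i^n$ in the set
$$y\in R_P,\qquad2\gamma t_ik^n<z_P-z<5\gamma t_ik^n.$$
In this set, (\ref{eq:act}) and (\ref{eq:box}) give $0<\phi_i(y)-z<(1+6\gamma)t_ik^n<\frac12t_i\kappa_i^n$. It is therefore contained in $L_i$, and we have shown that
\begin{equation}
\label{eq:pay}
\int_{L_i\cap(R_P\times\R)}u(t_i)\,dx\ge c\,k_P^D\,t_i^n.
\end{equation}

The numbers $k_P$ are bounded. Vitali's selection procedure provides a countable family ${\cal F}$ of good points, with pairwise disjoint boxes, such that the box of every good $P$ meets some $R_Q$ with $Q\in{\cal F}$ and $k_P\le2k_Q$. For such a pair, $[y_P-y_Q]_{8k_Q}\le2At_i\le t_i/\delta$. Hence $\beta_P\le8k_Q$, and $\beta_P$ is supported in $\{[y-y_Q]_{8k_Q}\le2t_i/\delta\}$. This box has measure $Ck_Q^{n(n-1)/2}t_i^{n-1}$. Since $n+1+\frac{n(n-1)}2=D$, inequality (\ref{eq:pay}) yields
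\begin{equation}
\label{eq:good}
t_i\int\sup_{P\ {\rm good}}\beta_P^{n+1}\,dy\le C\sum_{Q\in{\cal F}}k_Q^D\,t_i^n\le Cm_i.
\end{equation}

\paragraph{End of the proof of Proposition \ref{p:bar}.}
The definition of $\kappa_i$, together with (\ref{eq:bad}) and (\ref{eq:good}), gives
$$E_i\le\lambda^{-1}E_{i-1}+\frac{1-\lambda^{-1}}2\,E_{i+1}+Cm_i,\qquad E_{-1}=0.$$
We sum over $i\ge0$. Since $\sum E_i$ is finite, the first two terms on the right can be absorbed, and (\ref{eq:summ}) gives $\sum E_i\le C\|b\|_1$ with $C=C(n)$.

Choose $i_*$ such that $\|u(t_{i_*})-b\|_1\le\eta$. Define $\psi$ by $\psi(t_i,\cdot)=z_0-\phi_i$ for $0\le i\le i_*$, extended affinely in $t$ between these times, and constantly for $t\le t_{i_*}$ and for $t\ge T$. Then $\psi\in X$ is non-negative and vanishes for $t\ge T$. By (\ref{eq:slope}), we have $|\partial_j\psi|\le2\kappa_i^{n-j}$ on $I_i$, for every $i\ge0$ and $0\le j\le n-1$. As $(n-j)p_j=n+1$, the second inequality in (\ref{eq:bar}) follows. The first one follows from (\ref{eq:summ}) and the conservation of mass:
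$$\int_{z>z_0}u(T)\,dx=\|b\|_1-V_0\le\|b\|_1-V_{i_*}=\int_{z>z_0-\psi(0,y)}u(t_{i_*})\,dx.$$
\enpr

\section{The size of polar sets}\label{s:size}

We begin with $n=2$, where $N(\psi)=\|\partial_t\psi\|_{3/2}+\|\partial_y\psi\|_3$. Recall that a compact set $K\subset\R$ has positive logarithmic capacity when it carries a probability $\mu$ such that $\iint\log\frac1{|y-y'|}\,d\mu\,d\mu$ is finite. This is the same as $\mu\in H^{-1/2}(\R)$, because the kernel of $G=(1-\partial_y^2)^{-1/2}$ has a logarithmic singularity.

\begin{thm}
\label{th:log}
When $n=2$, a compact set $K\subset\R$ is polar if and only if its logarithmic capacity is zero. Thus the Cauchy problem with datum $a\in{\cal M}(\R^2)$ is solvable if and only if $|a|(K\times\R)=0$ for every compact $K$ of zero logarithmic capacity.
\end{thm}

\bepr

For $\psi\in X$, the boundedness of the Hilbert transform on $L^3$ gives
$$\|\psi(0)\|_{\dot H^{1/2}}^2=-2\iint\partial_t\psi\ |\partial_y|\psi\,dy\,dt\le C\|\partial_t\psi\|_{3/2}\|\partial_y\psi\|_3.$$
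The low frequencies of $\psi(0)$ are controlled by (\ref{eq:slice}) and the Hausdorff--Young inequality. Hence $\|\psi(0)\|_{H^{1/2}}\le CN(\psi)$. If $K$ carries a probability $\mu\in H^{-1/2}$ and $\psi(0)\ge1$ on $K$, then $1\le\int\psi(0)\,d\mu\le CN(\psi)$. So $K$ is not polar.

Conversely, suppose that $K$ is not polar. For small $c>0$, the convex set $\{\psi(0)|_K:N(\psi)\le c\}$ does not meet the open convex set $\{\varphi\in C(K):\min\varphi>1\}$. Separating them, we find a probability $\mu$ on $K$ such that $|\int\psi(0)\,d\mu|\le N(\psi)/c$ for all $\psi\in X$. By the Hahn--Banach theorem, there exist $v\in L^3$ and $J\in L^{3/2}$ on $(0,1)\times\R$ such that
$$\partial_tv+\partial_yJ=0,\qquad v(0)=\mu.$$
Let us mollify $\mu$, $v$ and $J$ in $y$, keeping the same letters; their norms do not increase. Now $v(t)=\mu-\partial_y\int_0^tJ$ is absolutely continuous with values in $L^2$, and $e(t)=\langle Gv(t),v(t)\rangle$ satisfies
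$$e'(t)=2\langle\partial_yGv(t),J(t)\rangle,\qquad e(t)=\langle Gv(t),\mu\rangle+\left\langle\partial_yGv(t),\int_0^tJ\right\rangle.$$
The operator $G$ maps $L^3(\R)$ into $W^{1,3}(\R)\subset L^\infty(\R)$. Choosing a time $t$ at which $\|v(t)\|_3$ does not exceed the space-time norm $\|v\|_3$, we obtain
$$e(0)\le e(t)+\int_0^1|e'|\le C\|v\|_3\,(1+\|J\|_{3/2}).$$
This bound does not depend on the mollification. Hence $\mu\in H^{-1/2}$.
\enpr

\bigskip

In every dimension, we have the following criteria.

\begin{prop}
\label{p:dim}
A compact set $K\subset\R^{n-1}$ with ${\cal H}^{n-2}(K)<\infty$ is polar.

If a finite measure $\mu\ge0$ on $\R^{n-1}$ satisfies $\mu(B(y,r))\le Cr^{n-1-\alpha}$ for all $y$ and all $r\le1$, where $0\le\alpha<\frac1{n-1}$, then it vanishes on polar sets.
\end{prop}

\bepr

Given $r<1$, cover $K$ by finitely many balls $B(y_l,r_l)$ with $r_l\le r$ and $\sum r_l^{n-2}\le C$. The function
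$$\psi_l=\left(1-t/r_l^n\right)_+\min\left(1,(2-|y-y_l|/r_l)_+\right)$$
satisfies $|\partial_j\psi_l|^{p_j}\le r_l^{-n-1}$, and its support has measure $Cr_l^{2n-1}$. Thus $\max_l\psi_l$ is bounded in $X$ independently of $r$, equals $1$ on $\{0\}\times K$, and vanishes for $t\ge r^n$. As in Lemma \ref{l:dif}, suitable convex combinations of these functions, with $r\to0$, tend to zero in $X$. So $K$ is polar.

For the second assertion, let $\mu_t$ be the mollification of $\mu$ at scale $t^\beta$, where $\beta=\frac{n-1}n$. Then $\mu_t\le Ct^{-\alpha\beta}$, and $\partial_t\mu_t+{\rm div}_yJ=0$ for a field satisfying $|J|\le t^{-1/n}\mu_t$. Therefore
$$\int\mu_t^{n+1}dy\le Ct^{-(n-1)\alpha},\qquad\int|J|^qdy\le Ct^{-\frac qn-(q-1)\alpha\beta}.$$
Since $\alpha\beta<\frac1n$, both are integrable over $(0,1)$ when $1\le q\le\frac{n+1}2$. This range contains the exponents conjugate to $p_1,\ldots,p_{n-1}$. It follows that $\int\psi(0)\,d\mu\le CN(\psi)$ on $X$, and we conclude with (\ref{eq:cut}).
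\enpr

\begin{cor}
For every $n\ge2$, no solution has an initial datum with an atom, or with mass on a vertical hyperplane. In particular (\ref{eq:B}) has no fundamental solution, and $S_t\rho_\epsilon\to0$ in $L^1_{\rm loc}(\R^n)$ for every $t>0$.
\end{cor}

\section{Uniqueness under partial regularity}\label{s:uniq}

Let $H$ be a linear hyperplane of $\R^n$. We say that a measure $a$, or a solution $u$, is {\em $H$-regular} if
$$\|a(\cdot+h)-a\|_{\cal M}\to0,\qquad\hbox{respectively}\qquad\sup_{t>0}\|u(t,\cdot+h)-u(t)\|_1\to0,$$
as $h\to0$ in $H$. For $n=2$, these data are the ones of \cite[Theorem 7.1]{Ser}.

\begin{thm}
\label{th:uniq}
Let $a\ge0$ be $H$-regular. There is exactly one non-negative $H$-regular solution $u$ with initial datum $a_d$, and $S_t(a*\rho_\epsilon)\to u(t)$ in $L^1_{\rm loc}(\R^n)$ as $\epsilon\to0$, for every $t>0$.
\end{thm}

\bepr

By contraction, every limit in Theorem \ref{th:main} is $H$-regular. It thus suffices to show that two non-negative $H$-regular solutions $u,u'$ with the same datum $a_d$ coincide. They have the same constant mass $M$. Let $\omega(r)$ be a common modulus for translations $h\in H$ with $|h|\le r$.

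Write $x=(\sigma,h)\in\R\times H$ in orthonormal coordinates. Entropy solutions that depend only on $(t,\sigma)$ obey $\partial_tU+\partial_\sigma g(U)=0$, where $g$ is a polynomial of degree at least $2$ with $g(0)=0$. Let $S^1_t$ be the corresponding semigroup. We need a one-dimensional fact in the spirit of \cite{LP}: if two families $c_s,c_s'\ge0$ in $L^1\cap L^\infty(\R)$ have the same narrow limit as $s\to0$, then
\begin{equation}
\label{eq:oneD}
S^1_{t-s}c_s-S^1_{t-s}c_s'\longrightarrow0\quad\hbox{in }L^1_{\rm loc}(\R),\qquad\forall t>0.
\end{equation}
Indeed, given $\eta>0$, the primitives vanishing at $-\infty$ satisfy $W(\sigma-\eta)-\eta\le W'(\sigma)\le W(\sigma+\eta)+\eta$ for small $s$. These inequalities persist in time, by the comparison principle for $\partial_tW+g(\partial_\sigma W)=0$. This proves (\ref{eq:oneD}) in the sense of distributions. Besides, $g$ is uniformly convex or concave on some half-line $[\ell,\infty)$. Oleinik's inequality for $S^1_t\max(c_s,\ell)$ then bounds $S^1_tc_s$ uniformly at positive times, and likewise for $c_s'$. The compactness argument of Lemma \ref{l:comp} makes the convergence strong.

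Choose a probability density $\zeta\in C_c^1(H)$ whose support has diameter at most $r$, a cut-off $\theta\in C^1_c(\R)$ with $0\le\theta\le1$, and a ball ${\cal B}\subset H$. For $e\in{\cal B}$ and $0<s<t$, set $\zeta_e=\zeta(\cdot-e)$ and
$$U_{s,e}(t)=S^1_{t-s}\int_Hu(s,\cdot,h)\,\zeta_e(h)\,dh.$$
Define $U'_{s,e}$ from $u'$ in the same way. We apply (\ref{eq:K}) to $u$ and $U_{s,e}$ between the times $s$ and $t$, with the test function $\theta(\sigma)\zeta_e(h)$, and we integrate in $e$. The contribution of time $s$ is at most $\omega(r)$. Because $U_{s,e}\ge0$, the flux in (\ref{eq:K}) is bounded by $C(u+u^{n+1})$, which is locally integrable up to $t=0$ by Proposition \ref{p:int}. Hence
$$\int_{\cal B}de\int(u-U_{s,e})_+(t)\,\theta\,\zeta_e\,dx\le\omega(r)+o(1),$$
where $o(1)$ tends to zero with $t$, uniformly in $s$. The same holds for $u'$.

We now integrate the inequality
$$\max(u,u')\le U_{s,e}+|U_{s,e}-U'_{s,e}|+(u-U_{s,e})_++(u'-U'_{s,e})_+$$
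against $\theta\zeta_e\,dx\,de$. The first term contributes at most $M$. The contribution of the second one vanishes as $s\to0$, by (\ref{eq:oneD}) and dominated convergence in $e$. With $\Theta=\theta\int_{\cal B}\zeta_e\,de$, which takes values in $[0,1]$, we get
$$\int\max(u,u')(t)\,\Theta\,dx\le M+2\omega(r)+o(1).$$
Since $\|u(t)-u'(t)\|_1=2\int\max(u,u')(t)\,dx-2M$, the narrow convergence to $a_d$ implies
$$\limsup_{t\to0}\|u(t)-u'(t)\|_1\le4\omega(r)+4\int(1-\Theta)\,da_d.$$
The right-hand side can be made arbitrarily small. By contraction, $u=u'$.
\enpr

\section*{Appendix}

\subsection*{The escape of mass}

Theorem \ref{th:main} implies that approximate solutions need not be tight, even when the data are supported in a fixed compact set. This disagrees with Propositions 4.1 and 6.1 of \cite{Ser}, which assert a uniform moment bound and the conservation of the horizontal projection in the limit. We have used neither of them, and here is a direct verification of the escape.

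Let $n=2$, and let $b\ge0$ be bounded, of mass one and supported in $[0,\epsilon]\times[0,1]$. Since $u\le Ct^{-1/2}$, the support of $u(t)$ lies in $\{0\le y\le\epsilon+C\sqrt t,\ z\ge0\}$. By (\ref{eq:plane}), the mass $m(t)$ below the height $R$ is non-increasing, and $\iint_{0<z<R}u^3\le3R$. The H\"older inequality then gives
$$m(T)^3\int_0^T\frac{dt}{(\epsilon+C\sqrt t\,)^2}\le3R^3.$$
The integral grows like $\log\frac1\epsilon$. Thus $m(T)\to0$ as $\epsilon\to0$, for every $R$ and every $T>0$.

\subsection*{Solutions that change sign}

Let $n$ be odd and $a=g(y)\otimes\delta_{z=0}$, with $0\le g\in L^1(\R^{n-1})$. This measure is diffuse, since polar sets are negligible. Theorem \ref{th:main} provides a solution $u^+\ge0$ with datum $a$, and a solution $u^-\le0$ with datum $-a$. As in the proof of Proposition \ref{p:loss}, they are supported in $z\ge0$ and $z\le0$ respectively.

Their sum $u$ satisfies $f(u)=f(u^+)+f(u^-)$, hence solves (\ref{eq:B}). It inherits the inequalities for the entropies $(u-\ell)_+$, $\ell\ge0$, from $u^+$, and those for $(\ell-u)_+$, $\ell\le0$, from $u^-$. Together with the conservation law, these imply all the entropy inequalities. So $u$ is a solution with initial datum zero. The zero datum therefore has infinitely many solutions, which are analogues of the one-dimensional $N$-waves.

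\end{document}
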